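# Effectivity of Chern classes of Borel orbits in spherical varieties

Claude

*Autonomous unpublished manuscript*

ABSTRACT

We prove that every orbit of a Borel subgroup in a complex spherical variety has an effective Chern-Schwartz-MacPherson class, and that its torus-equivariant class is positive in the sense of Graham. No condition is imposed on the group, the stabilizers, or the singularities.

## 1. Introduction

Let $G$ be a connected reductive complex algebraic group, with a Borel subgroup $B$ and a maximal torus $T\subseteq B$. A normal $G$-variety $X$ is *spherical* if it has a dense $B$-orbit. In that case it has only finitely many $B$-orbits [Bri86, Vin86]. Examples include toric varieties, flag varieties, equivariant compactifications of reductive groups, and the variety of complete quadrics.

Each $B$-orbit $O\subseteq X$ has a *Chern-Schwartz-MacPherson class*
$$c_{SM}(O)\in A_*(\overline O).$$
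When $X$ is smooth, the images of these classes in $A_*(X)$ add up to $c(T_X)\cap[X]$.

The classes are known to be effective at the two extremes of the theory. If $X$ is toric, then $c_{SM}(O)=[\overline O]$ by the formula of Ehlers; see [BBF92]. If $X$ is a flag variety, then $O$ is a Schubert cell, and effectivity was conjectured by Aluffi and Mihalcea [AM09, AM16]. It was proved by Huh for Grassmannians [Huh16], and by Aluffi, Mihalcea, Schürmann, and Su for all flag varieties [AMSS23].

For orbits of $G$, effectivity follows from the global generation of the logarithmic tangent bundle of a smooth toroidal variety [BB96, Bri07]. The resulting Chern classes are studied in [BK05, Kir06, BJ08]. These results leave the following question.

QUESTION 1. *Is $c_{SM}(O)$ effective for every $B$-orbit $O$ in every spherical variety?*

The arguments for Schubert cells do not answer it. The criterion of [Huh16] requires a log-resolution of $\overline O$ with finitely many $B$-orbits, a property that already fails for Bott-Samelson resolutions in general. The proof in [AMSS23] uses a relation between Chern and Segre classes that is specific to $G/B$.

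Our main result is that the answer is yes.

THEOREM 2. *Let $X$ be a $G$-variety with finitely many $B$-orbits, and let $O$ be one of them. Then every homogeneous component of $c_{SM}(O)$ is represented by an effective cycle on $\overline O$.*

The variety $X$ need not be smooth, normal, or complete. By additivity we obtain the following.

COROLLARY 3. *Every $B$-stable constructible subset of a spherical variety has an effective Chern-Schwartz-MacPherson class. In particular, this holds for all $B$-orbit closures.*

The same proof controls the equivariant classes. We identify a character $\lambda$ of $T$ with the equivariant first Chern class of the representation $\mathbb C_\lambda$. The positive roots are the roots of $B$.

THEOREM 4. *In the situation of Theorem 2, suppose that $X$ has a $T$-equivariant closed embedding in a smooth variety. Then, in equivariant Borel-Moore homology,*
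$$c^T_{SM}(O)=\sum_{S\subseteq\overline O}f_S\,[\overline S]_T,$$
*where $S$ runs over $B$-orbits and each $f_S$ is a polynomial in the simple roots with nonnegative integer coefficients.*

For $X=G/B$, this is the form of equivariant positivity conjectured in [AM16].

The effective cycles come from isotropy Lie algebras. For a $B$-orbit $S$, let
$$\Sigma_S=\{(x,\xi)\mid x\in S,\ \xi\in\mathfrak b_x\}\subseteq X\times\mathfrak b .$$
The use of these bundles together with logarithmic vector fields, and the observation that they all have the same dimension, are due to Huh [Huh16, Section 3]. We work on an arbitrary equivariant log-resolution, where the zero locus of the universal vector field may have excess dimension. Its localized Chern class still pushes forward to a cycle
$$\sum_S m(O,S)\,[\overline{\Sigma_S}],\qquad m(O,S)\in\mathbb Z,$$
which determines $c_{SM}(O)$. Because of the excess, there is no evident sign for the integers $m(O,S)$.

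We prove that they are nonnegative by induction on the root system. If the stabilizer in $B$ of a point of $S$ contains a noncentral torus, we pass to the fixed locus of that torus. The main difficulty is the case of unipotent stabilizers, where no such torus is available. There we show that, once the automorphisms of the homogeneous space are taken into account, its little Weyl group contains the reflections in all short roots. This places $S$ in the open orbit of a proper parabolic subgroup, and the induction continues with the Levi quotient.

Section 3 constructs the integers $m(O,S)$, and Section 4 gives three rules for comparing them. Sphericity enters in Section 5.

## 2. Preliminaries

### 2.1

All varieties are complex. We write $c_{SM}(U)$ for the value of MacPherson's natural transformation [Mac74], [Ful98, Example 19.1.7] on the indicator function of $U$. Its component of dimension $k$ is $c_{SM}(U)_k$.

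Let a connected linear algebraic group $K$ act on $X$, and let $O$ be an orbit. By a *log-resolution of $O$* we mean a proper $K$-equivariant morphism $\pi:Y\to\overline O$ such that $Y$ is smooth and irreducible, $\pi^{-1}(O)\to O$ is an isomorphism, and $D=Y\setminus\pi^{-1}(O)$ is a simple normal crossings divisor. These exist by functorial resolution of singularities [Kol07]. By [Alu99, GP02],
$$c_{SM}(O)=\pi_*\big(c(T_Y(-\log D))\cap[Y]\big).\tag{1}$$

For a torus $T\subseteq K$, Ohmoto constructed an equivariant transformation $c^T_{SM}$ on varieties that embed equivariantly in smooth ones [Ohm06]. Formula (1) holds for it as well, by inclusion-exclusion over the intersections of the components of $D$.

### 2.2

Let $s$ be a section of a rank $d$ vector bundle $F$ on a smooth variety $M$ of dimension $n$, with zero scheme $Z$. The *localized top Chern class* of $s$ is
$$\mathbb Z(s)=\{c(F)\cap s(Z,M)\}_{n-d}\in A_{n-d}(Z),$$
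where $s(Z,M)$ is the Segre class. It pushes forward to $c_d(F)\cap[M]$, and its formation commutes with flat pullback and with refined pullback along regular embeddings [Ful98, Section 14.1].

We also use the fact that $c(T_M)\cap s(Z,M)$ depends only on the scheme $Z$, and not on the smooth variety $M$ containing it [Ful98, Example 4.2.6].

### 2.3

We collect the results on spherical varieties needed in Section 5. A general reference is [Tim11].

Let $X=G/H$ be spherical, with open $B$-orbit $X^\circ$. The *rank* of a $B$-orbit $S=B\cdot x$ is $\dim T$ minus the dimension of a maximal torus of $B_x$. Let $\Xi$ be the lattice of weights of $B$-eigenfunctions in $\mathbb C(X)$; its rank is that of $X^\circ$. Let $P(X)\supseteq B$ be the stabilizer of $X^\circ$.

The *spherical roots* of $X$ form a linearly independent subset $\Gamma\subseteq\Xi_{\mathbb Q}$, contained in the rational span of the roots of $G$. The reflections of $\Xi_{\mathbb Q}$ in the spherical roots generate the *little Weyl group* $W_X$ [Bri90]. Write $W$ for the Weyl group of $G$, and $P_\alpha\supseteq B$ for the minimal parabolic subgroup of a simple root $\alpha$.

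**(S1)** The identity component of $\mathrm{Aut}_G(X)=N_G(H)/H$ is a torus of dimension $\mathrm{rank}\,\Xi-|\Gamma|$ [BP87].

**(S2)** The simple roots of the Levi subgroup of $P(X)$ are orthogonal to $\Xi$. If $P(X)=B$, then each spherical root is a positive multiple of a simple root or of a sum of two distinct simple roots. The second assertion is read from the classification in rank one [Akh83]; see the tables in [Was96, BL11].

**(S3)** Say that $\alpha$ *raises* $S$ to $S'$ if $S'$ is the open $B$-orbit in $P_\alpha S$ and $S'\ne S$. Every orbit other than $X^\circ$ is raised by some simple root. There is an action of $W$ on the set of $B$-orbits such that, whenever $\alpha$ raises $S$ to $S'$, one of the following holds [Kno95]:

- $\mathrm{rank}\,S'=\mathrm{rank}\,S+1$;
- $\mathrm{rank}\,S'=\mathrm{rank}\,S$ and $S'=s_\alpha\cdot S$.

**(S4)** If $\mathrm{rank}\,\Xi=\dim T$, then $W_X$ is a subgroup of $W$, and it is the stabilizer of $X^\circ$ for the action in (S3) [Kno95, Section 6].

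**(S5)** If $X$ is an orbit in a $G$-variety $X_1$, then the inclusion extends to a proper $G$-morphism $X'\to X_1$ from a smooth toroidal embedding $X'$ of $X$. The boundary $X'\setminus X$ is a union of smooth $G$-stable divisors. By the local structure theorem [Tim11, Section 29], the total space of the normal bundle of each of these divisors has a dense $B$-orbit. It therefore has finitely many $B$-orbits.

## 3. Isotropy cycles

Throughout this section, $K$ is a connected linear algebraic group of dimension $b$, with Lie algebra $\mathfrak k$ and maximal torus $T$. It acts on $X$ with finitely many orbits.

### 3.1

Consider the closed subset
$$Z_K(X)=\{(x,\xi)\mid\xi\in\mathfrak k_x\}\subseteq X\times\mathfrak k .$$
Its part over an orbit $S$ is a vector bundle $\Sigma_S\to S$ of rank $b-\dim S$. Thus the irreducible components of $Z_K(X)$ are the closures $\overline{\Sigma_S}$. They all have dimension $b$, and they form a basis of $A_b(Z_K(X))$.

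Let $\pi:Y\to\overline O$ be a log-resolution of an orbit $O$ of dimension $d$, and put $F=T_Y(-\log D)$. The components $D_i$ of $D$ are $K$-stable. Differentiating the action therefore gives a section $s$ of the pullback of $F$ to $Y\times\mathfrak k$, linear in the second variable.

Linearize each $\mathcal O(D_i)$ so that its canonical section is invariant. Let $K_y^\flat$ be the subgroup of $K_y$ that acts trivially on all the lines $\mathcal O(D_i)_y$. In local coordinates at $y$, a logarithmic vector field has the form
$$\sum_i a_iz_i\partial_{z_i}+\sum_j b_j\partial_{z_j}.$$
It vanishes as an ordinary vector field at $y$ when all $b_j(y)$ are zero. The numbers $a_i(y)$ are then its weights on the normal lines to the $D_i$. Hence
$$s(y,\xi)=0\quad\Longleftrightarrow\quad\xi\in\mathrm{Lie}(K_y^\flat).\tag{2}$$
In particular, $\pi\times\mathrm{id}$ maps the zero locus of $s$ properly into $Z_K(X)$.

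DEFINITION 5. The *isotropy cycle* of $O$ is
$$\mathrm{Is}_K(O):=(\pi\times\mathrm{id})_*\mathbb Z(s)=\sum_S m_K(O,S)\,[\overline{\Sigma_S}]\in A_b(Z_K(X)).$$

We have $m_K(O,O)=1$, and $m_K(O,S)=0$ unless $S\subseteq\overline O$. The integer $m_K(O,S)$ can be computed in any $K$-stable open subset containing $O$ and $S$. Independence of $\pi$, in the generality we need, is proved in Proposition 8.

*Example* 6. Let $K$ be the upper triangular subgroup of $SL_2$, acting on $\mathbb C^2\setminus\{0\}$. The orbits are $O=\{y\neq0\}$ and $S=\{y=0\}$. In the frame $\partial_x,\,y\partial_y$, the universal vector field is $(ux+vy,\,-u)$, where $u,v$ are coordinates on $\mathfrak k$. Its zero scheme is $\{u=vy=0\}$, so
$$\mathrm{Is}_K(O)=[\overline{\Sigma_O}]+[\overline{\Sigma_S}].$$
In $\mathbb P^2$, these two terms give $c_{SM}(O)=[\mathbb P^2]+[\text{line}]$. Note that the stabilizers along $S$ are unipotent.

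### 3.2

Let $\mathbb C^*$ scale $\mathfrak k$ with weight $\hbar$, and let $T$ act diagonally on $X\times\mathfrak k$. Homotopy invariance of equivariant Borel-Moore homology [EG98] gives an identification
$$H_*^{T\times\mathbb C^*}(X\times\mathfrak k)\simeq H_*^T(X)[\hbar].$$

PROPOSITION 7. *The isotropy cycle has the following properties.*

(i) *If $\mathrm{Is}_K(O)$ is effective, then each $c_{SM}(O)_k$ is represented by an effective cycle on $\overline O$.*

(ii) *If $X$ embeds $T$-equivariantly in a smooth variety, then the equivariant class of $\mathrm{Is}_K(O)$ is $\sum_k\hbar^k\,c^T_{SM}(O)_k$.*

*Proof.* For (i), we may assume $X=\overline O$. The section $s$ extends to a section $\bar s$ of $F\boxtimes\mathcal O(1)$ on $Y\times\mathbb P(\mathfrak k\oplus\mathbb C)$. Its zero locus maps into the closure of $Z_K(X)$, which has dimension $b$ and no component at infinity. So the pushforward of $\mathbb Z(\bar s)$ is the closure $V$ of the cycle $\mathrm{Is}_K(O)$.

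Let $h=c_1(\mathcal O(1))$, and let $\mathrm{pr}$ be the projection to $X$. Since
$$c_d(F\boxtimes\mathcal O(1))=\sum_j h^jc_{d-j}(F),$$
formula (1) gives
$$c_{SM}(O)_k=\mathrm{pr}_*\big(h^{b-k}\cap V\big)\qquad(0\le k\le d).$$
The right side is effective when $V$ is, because $\mathcal O(1)$ is globally generated.

For (ii), note that $s$ is an equivariant section of $F\otimes\mathbb C_\hbar$. Its equivariant localized class pushes forward to the top-dimensional equivariant homology of $Z_K(X)$, which is the group of cycles of dimension $b$. It therefore equals the equivariant class of $\mathrm{Is}_K(O)$. Its image in $H_*^T(X)[\hbar]$ is
$$\pi_*\big(c_d^{T\times\mathbb C^*}(F\otimes\mathbb C_\hbar)\cap[Y]\big),$$
and the equivariant form of (1) finishes the proof. $\square$

PROPOSITION 8. *Suppose $X$ is smooth. The classes $[\overline{\Sigma_S}]$ are linearly independent over $\mathbb Q$ in $H_*^T(X;\mathbb Q)[\hbar]$. Consequently, the integers $m_K(O,S)$ are determined by Proposition 7(ii) and do not depend on $\pi$.*

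*Proof.* We use rational coefficients. For an orbit $K/K_x$, the ring $H_T^*(K/K_x)$ is a direct summand of $H^*_{K_x^\circ}(K/T)$. The latter vanishes in odd degrees, because both $K/T$ and the classifying space of $K_x^\circ$ have only even cohomology. By the long exact sequence for a closed subset, every locally closed union of orbits has only even equivariant homology. Hence $H_*^T(X_1)\to H_*^T(X)$ is injective for every closed $K$-stable subset $X_1$.

Suppose that $\sum n_S[\overline{\Sigma_S}]=0$ is a nontrivial relation. Let $X_1$ be the union of the $\overline S$ with $n_S\neq0$. The relation already holds in $H_*^T(X_1)[\hbar]$.

Choose $S$ of largest dimension with $n_S\ne0$, so that $S$ is open in $X_1$. The bundle $\Sigma_S$ is the kernel of the surjection $S\times\mathfrak k\to T_S$. Restricting the relation to $S$ gives
$$n_S\big(\hbar^{\dim S}+\text{lower powers of }\hbar\big)\cap[S]=0,$$
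a contradiction. $\square$

## 4. Reductions

In this section, $X$ is smooth, and the connected linear algebraic group $K$ acts on it with finitely many orbits.

### 4.1

The first two lemmas allow us to enlarge the group and to divide by a normal subgroup.

LEMMA 9. *Let $K'\subseteq K$ be a closed connected subgroup with the same orbits on $X$ as $K$. If $\mathrm{Is}_K(O)$ is effective, then so is $\mathrm{Is}_{K'}(O)$.*

*Proof.* Compute both cycles with one $K$-equivariant log-resolution. By Section 2.2, $\mathrm{Is}_{K'}(O)$ is the refined pullback of $\mathrm{Is}_K(O)$ along $\mathfrak k'\hookrightarrow\mathfrak k$.

For each $S$, the intersection $\overline{\Sigma_S}\cap(X\times\mathfrak k')$ lies in $Z_{K'}(X)$, which has the expected dimension $\dim\mathfrak k'$. The intersection is therefore proper, and its components have positive multiplicities [Ful98, Proposition 7.1]. $\square$

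LEMMA 10. *Let $K\to K'$ be a surjective homomorphism with connected kernel $N$. Let $f:X\to X'$ be a smooth surjective equivariant morphism to a $K'$-variety, whose fibers are the $N$-orbits. Then*
$$m_K(O,S)=m_{K'}(f(O),f(S))$$
*for all $K$-orbits $O$ and $S$.*

*Proof.* The map $f$ gives a bijection between orbits. Write $O'=f(O)$ and $S'=f(S)$. Let $T_f$ be the relative tangent bundle, and let $e$ be the equivariant top Chern class of $T_f\otimes\mathbb C_\hbar$.

If $Y'$ is a log-resolution of $O'$, then $Y=X\times_{X'}Y'$ is a log-resolution of $O$. Its logarithmic tangent bundle is an extension of the pullback of that of $Y'$ by the pullback of $T_f$. Thus
$$[\mathrm{Is}_K(O)]=e\cap f^*[\mathrm{Is}_{K'}(O')]\quad\text{in }H_*^T(X)[\hbar].$$

Next let $V\subseteq X\times\mathfrak k$ be the inverse image of $\overline{\Sigma_{S'}}$. On $V$ the universal vector field is vertical, so it is a section of $T_f$. Since $\mathrm{Lie}(N)$ spans $T_f$ at every point, the zero scheme of this section is an affine bundle over $X\times_{X'}\overline{\Sigma_{S'}}$. It is reduced and irreducible of dimension $\dim K$, and it contains $\Sigma_S$. Hence it equals $\overline{\Sigma_S}$, and
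$$[\overline{\Sigma_S}]=e\cap f^*[\overline{\Sigma_{S'}}].$$
Now apply Proposition 8. $\square$

### 4.2

Suppose now that $K$ is solvable. Let $A\subseteq T$ be a subtorus, and let $C$ be its centralizer in $K$. This is a connected solvable group with maximal torus $T$. We use the structure theory of solvable groups as in [Bor91].

For every orbit $O$, the fixed locus $O^A$ is either empty or a single $C$-orbit. Indeed, suppose that $A$ fixes $x$ and $kx$. Then $A$ and $k^{-1}Ak$ lie in $K_x^\circ$. After multiplying $k$ on the right by an element of $K_x^\circ$, we may assume that they lie in one torus. That torus injects into the commutative quotient of $K$ by its unipotent radical, so $k$ centralizes $A$.

In particular, $C$ has finitely many orbits on the smooth variety $X^A$. The next statement is a version, for isotropy cycles, of localization in the style of Bott [Bot67].

PROPOSITION 11. *Suppose $S^A\ne\emptyset$. Then*
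$$m_K(O,S)=m_C(O^A,S^A),$$
*where the right side is zero if $O^A$ is empty.*

The remainder of Section 4 proves this proposition. We keep the notation $Y,D,F,s$ of Section 3.1, and write $\mathfrak a\subseteq\mathfrak t\subseteq\mathfrak c$ for the Lie algebras of $A\subseteq T\subseteq C$.

### 4.3

Let $Y_0$ be the union of those components of $Y^A$ over which $A$ acts trivially on every $\mathcal O(D_i)$. It is smooth and $C$-stable, and it contains $O^A$.

For $y\in Y_0$, the surjection
$$T_yY\longrightarrow\bigoplus_{D_i\ni y}\mathcal O(D_i)_y$$
remains surjective on $A$-invariants. Thus $Y_0$ is transverse to all strata of $D$. It follows that $Y_0$ is empty if $O^A$ is empty, and is a log-resolution of the $C$-orbit $O^A$ otherwise.

Let $F_0$ be the logarithmic tangent bundle of $Y_0$, and let $\mathcal N$ be its normal bundle in $Y$. Transversality gives an exact sequence
$$0\longrightarrow F_0\longrightarrow F|_{Y_0}\longrightarrow\mathcal N\longrightarrow0.\tag{3}$$
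Write $s_0$ for the universal section of $F_0$ on $Y_0\times\mathfrak c$.

We compare $s$ and $s_0$ over a suitable open subset of $\mathfrak c$. Let $E\to Y$ be the product of the $\mathbb C^*$-bundles of the $\mathcal O(D_i)$. The stabilizer in $K$ of a point of $E$ over $y$ is $K_y^\flat$.

The torus $T$ has only finitely many stabilizers on the three varieties $\mathfrak k$, $E$, and $T_Y$. Remove from $\mathfrak t$ the Lie algebras of those stabilizers that do not contain $A$. What remains is an open set $\mathfrak t^\circ$ that meets $\mathfrak a$ and has the following property:

$(*)$ If an element of $\mathfrak t^\circ$ is tangent to the stabilizer of a point of $\mathfrak k$, $E$, or $T_Y$, then $A$ fixes that point.

Let $U\subseteq\mathfrak c$ be the inverse image of $\mathfrak t^\circ$ under the projection $\mathfrak c\to\mathfrak t$. The semisimple part $\xi_s$ of any $\xi\in U$ is $C$-conjugate to an element of $\mathfrak t^\circ$.

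LEMMA 12. *The sections $s|_{Y\times U}$ and $s_0|_{Y_0\times U}$ have the same zero scheme and the same localized top Chern class.*

*Proof.* Suppose $s(y,\xi)=0$ with $\xi\in U$. Acting by $C$, we may assume $\xi_s\in\mathfrak t^\circ$. By (2), $\xi$ lies in the Lie algebra of the algebraic group $K_y^\flat$, and hence so does $\xi_s$. Applying $(*)$ to $E$ gives $A\subseteq K_y^\flat$. That is, $y\in Y_0$.

Applying $(*)$ to $T_Y$ shows that the kernel of $\xi_s$ on $T_yY$ lies in $T_yY_0$. Therefore $\xi_s$ acts invertibly on $\mathcal N_y$, and so does $\xi$.

Near $y$, trivialize $\mathcal N$ and extend the surjection in (3) to a map $q:F\to\mathcal O_Y^{\oplus r}$, where $r=\mathrm{rank}\,\mathcal N$. The $r$ components of $q\circ s$ vanish on $Y_0\times U$, because $C$ preserves $Y_0$. Their derivative at $(y,\xi)$ in the normal directions is, up to sign, the action of $\xi$ on $\mathcal N_y$. So they generate the ideal of $Y_0\times U$ near $(y,\xi)$. This proves that the two sections have the same zero scheme $Z$.

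By the last statement of Section 2.2,
$$s(Z,Y\times U)=c(\mathcal N)^{-1}\cap s(Z,Y_0\times U).$$
By (3), we have $c(F)=c(F_0)c(\mathcal N)$ on $Z$. Hence the localized classes agree. $\square$

*Proof of Proposition 11.* By Lemma 12, the refined pullback of $\mathrm{Is}_K(O)$ to $X\times U$ equals the restriction of $\mathrm{Is}_C(O^A)$ to $X^A\times U$. We compare one coefficient on the two sides.

Applying $(*)$ to $\mathfrak k$ shows that $\mathrm{ad}\,\xi$ is invertible on $\mathfrak k/\mathfrak c$ for every $\xi\in U$. The map
$$K\times U\longrightarrow\mathfrak k,\qquad(k,\xi)\longmapsto\mathrm{Ad}(k)\xi$$
is therefore smooth. For an orbit $R$, let $V_R$ be the scheme-theoretic intersection $\overline{\Sigma_R}\cap(X\times U)$. By base change, the action map $K\times V_R\to\overline{\Sigma_R}$ is smooth.

It follows that $V_R$ is either empty or reduced of pure dimension $\dim C$. Thus the refined pullback of $[\overline{\Sigma_R}]$ is $[V_R]$. Moreover, the $K$-translates of any component of $V_R$ are dense in $\overline{\Sigma_R}$, so distinct $V_R$ have no common component.

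Finally, consider the bundle $\Sigma_{S^A}$ for the action of $C$. It meets $X^A\times U$, since $U$ meets $\mathfrak a$. This open part is irreducible of dimension $\dim C$ and lies in $\Sigma_S$, so its closure is a component of $V_S$. The coefficient of that component is $m_K(O,S)$ on one side and $m_C(O^A,S^A)$ on the other. $\square$

## 5. Borel orbits in spherical varieties

We return to the reductive group $G$, with root system $\Phi$. A root is called *short* if it has the smallest length in its irreducible component. In particular, all roots of a simply laced component are short.

### 5.1

We first locate the orbits to which Proposition 11 cannot be usefully applied.

LEMMA 13. *Let $X=G/H$ be spherical. Suppose that $\mathrm{rank}\,\Xi=\dim T$, and that the connected center $Z(G)^\circ$ surjects onto $\mathrm{Aut}_G(X)^\circ$. Then $W_X$ contains the reflection in every short root.*

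*Proof.* By (S1), we have $|\Gamma|\ge\dim T-\dim Z(G)$. Hence $\Gamma$ is a basis of $\mathbb Q\Phi$.

By (S4), the reflection in each spherical root is a reflection in $W$. We may therefore rescale $\Gamma$ so that it consists of roots. By (S2), $P(X)=B$, and each element of $\Gamma$ is a simple root or a sum of two distinct simple roots. Such a sum is a root only if the two simple roots are adjacent.

We claim that $\Gamma$ is a basis of the root lattice $\mathbb Z\Phi$. The Dynkin diagram is a forest, so its vertices can be colored with two colors, adjacent vertices receiving different colors. Change the signs of the simple roots of one color. In the resulting basis $e_i$ of $\mathbb Z\Phi$, each element of $\Gamma$ has the form $\pm e_i$ or $e_i-e_j$. A matrix with such columns is totally unimodular, which proves the claim.

It follows that $\Psi=W_X\cdot\Gamma$ is a root subsystem of $\Phi$ with $\mathbb Z\Psi=\mathbb Z\Phi$. Let $\beta$ be a short root in an irreducible component $\Phi_1$ of $\Phi$. Recall that the shortest nonzero vectors in the lattice of an irreducible root system are exactly its short roots.

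The lattice $\mathbb Z\Phi_1$ is the orthogonal direct sum of the lattices of the irreducible components of $\Psi\cap\Phi_1$. As a shortest vector, $\beta$ lies in one summand and is shortest there. Thus $\beta\in\Psi$, and $s_\beta\in W_X$. $\square$

PROPOSITION 14. *Let $X=G/H$ be spherical, and suppose that $Z(G)^\circ$ surjects onto $\mathrm{Aut}_G(X)^\circ$. Let $P\supseteq B$ be the parabolic subgroup whose Levi subgroup has as simple roots those that are not short. Then every $B$-orbit of rank $\dim T$ is contained in $P\cdot X^\circ$.*

*Proof.* Let $S$ have rank $\dim T$. By (S3), there is a sequence
$$S=S_0,\ S_1,\ \ldots,\ S_l=X^\circ$$
in which a simple root $\alpha_i$ raises $S_{i-1}$ to $S_i$. Ranks do not decrease along the sequence and cannot exceed $\dim T$. So every $S_i$ has rank $\dim T$, and $S_{i-1}=s_{\alpha_i}\cdot S_i$. In particular, Lemma 13 applies.

Write $S_i=w_i\cdot X^\circ$ with $w_i\in W$. Since $s_{\alpha_i}$ moves $S_i$, (S4) shows that $w_i^{-1}s_{\alpha_i}w_i\notin W_X$. By Lemma 13, $\alpha_i$ is not short. Thus $P_{\alpha_i}\subseteq P$, and $S_{i-1}\subseteq P\cdot S_i$ for every $i$. $\square$

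### 5.2

THEOREM 15. *Let $X=G/H$ be spherical. Then $m_B(O,S)\ge0$ for all $B$-orbits $O$ and $S$ in $X$.*

*Proof.* We argue by induction on the number of roots of $G$. If $G$ is a torus, there is only one orbit, and its multiplicity is $1$. Assume that $G$ is not a torus.

The torus $\mathrm{Aut}_G(X)^\circ$ permutes the finitely many $B$-orbits, so it preserves each of them. By Lemma 9, it suffices to prove the theorem for $G\times\mathrm{Aut}_G(X)^\circ$, which has the same roots as $G$. We may therefore assume that
$$Z(G)^\circ\longrightarrow\mathrm{Aut}_G(X)^\circ\quad\text{is surjective.}\tag{4}$$

Fix orbits with $S\subseteq\overline O$. Choose $x\in S$ so that a maximal torus $A$ of $B_x$ lies in $T$.

*Case 1: $A$ is not central in $G$.* Its centralizer $M$ in $G$ is a connected reductive group with fewer roots, and $B\cap M$ is a Borel subgroup of $M$.

For $z\in X^A$, taking $A$-invariants in the surjection $\mathfrak g\to T_zX$ shows that $M\cdot z$ is open in $X^A$. Hence the components of $X^A$ are homogeneous under $M$. They are spherical, since $B\cap M$ has finitely many orbits on $X^A$ by Section 4.2. Proposition 11 gives
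$$m_B(O,S)=m_{B\cap M}(O^A,S^A).$$
This is zero unless $O^A$ is nonempty and lies in the same component as $S^A$. In the remaining case it is nonnegative by induction.

*Case 2: $A$ is central in $G$.* Since $A$ fixes $x$, it acts trivially on $X$. By Lemma 10, applied to the identity map of $X$, we may replace $G$ by $G/A$. Condition (4) is preserved, and now $S$ has rank $\dim T$.

Let $P$ be as in Proposition 14. It is a proper subgroup of $G$, because each irreducible component of $\Phi$ has a short simple root. The open $P$-orbit $X_P=P\cdot X^\circ$ contains $S$, and hence also $O$. We may compute $m_B(O,S)$ in $X_P$.

Let $N$ be the unipotent radical of $P$, and write $X_P=P/P_z$. The morphism
$$f:P/P_z\longrightarrow P/NP_z$$
is smooth and surjective, and its fibers are the $N$-orbits. The target is homogeneous under the reductive group $P/N$, and the Borel subgroup $B/N$ has finitely many orbits on it. Since $P/N$ has fewer roots than $G$, Lemma 10 and induction give
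$$m_B(O,S)=m_{B/N}(f(O),f(S))\ge0.\qquad\square$$

*Remark* 16. Case 2 is needed even when the automorphism group is finite. The space $SO_5/GL_2$ has rank two, a finite automorphism group, and a little Weyl group of index two in $W$. It therefore has a nonopen $B$-orbit of rank two, whose stabilizers contain no nontrivial torus.

### 5.3

It remains to pass from homogeneous spaces to their embeddings.

PROPOSITION 17. *Let $X$ be a $G$-variety with finitely many $B$-orbits, and let $O$ be a $B$-orbit. For a suitable log-resolution of $O$,*
$$\mathrm{Is}_B(O)=\sum_{S\subseteq G\cdot O}m_B(O,S)\,[\overline{\Sigma_S}],$$
*where the multiplicities are computed in the homogeneous space $G\cdot O$. In particular, this cycle is effective.*

*Proof.* The homogeneous space $X_0=G\cdot O$ is spherical. Choose a smooth toroidal embedding $X'$ of $X_0$ with a proper morphism $X'\to X$, as in (S5). Let $\pi:Y\to X'$ be a log-resolution of $O$ in $X'$. The composite $Y\to X$ is a log-resolution of $O$ in $X$, and the isotropy cycle in $X$ is the pushforward of the one in $X'$. So it suffices to show that $m_B(O,S)=0$ for every $B$-orbit $S\subseteq X'\setminus X_0$.

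Let $\Delta$ be a boundary divisor containing $S$, and let $x\in S$. By (S5), the group $B_x$ has finitely many orbits on the normal line $\mathcal O(\Delta)_x$. Hence a general $\xi\in\mathfrak b_x$ acts nontrivially on this line.

On the other hand, the divisor $\pi^*\Delta$ is supported on $D$. By (2), if $s(y,\xi)=0$ and $\pi(y)=x$, then $\xi$ acts trivially on $\mathcal O(\Delta)_x$. Thus the image of the zero locus of $s$ does not contain $\Sigma_S$, and $m_B(O,S)=0$.

The remaining multiplicities are nonnegative by Theorem 15. $\square$

*Proof of Theorem 2.* Combine Proposition 17 with Proposition 7(i). $\square$

*Proof of Theorem 4.* We use the following theorem of Graham [Gra01, Theorem 3.2]. Let a connected solvable group act on a variety, and let $V$ be a subvariety stable under a maximal torus. Then the equivariant class of $V$ is a combination of classes of subvarieties stable under the whole group. The coefficients are polynomials, with nonnegative integer coefficients, in the weights of the Lie algebra of the unipotent radical.

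Apply this to the action of $(B\times\mathbb C^*)\ltimes\mathfrak b$ on $\overline O\times\mathfrak b$, where $\mathfrak b$ acts by translations on the second factor. The weights are $\hbar$, $\alpha$, and $\hbar+\alpha$, for positive roots $\alpha$. The stable subvarieties are the $\overline S\times\mathfrak b$.

By Proposition 17, the class of $\mathrm{Is}_B(O)$ is therefore a combination of the $[\overline S]_T$, whose coefficients are polynomials in $\hbar$ and the simple roots with nonnegative integer coefficients. Set $\hbar=1$ and use Proposition 7(ii). $\square$

*Remark* 18. Let $H\subseteq G$ be a connected spherical subgroup. Apply Lemma 10 to the action of $B\times H$ on $G$ and to the two quotients $G/H$ and $B\backslash G$. This identifies the multiplicities for $H$-orbits on the flag variety with those in Theorem 15. By Proposition 7(i), the Chern-Schwartz-MacPherson class of each such orbit is effective in the Chow group of its own closure.
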